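\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\BP{\mathbb P}
\def\BA{\mathbb A}
\def\sA{\mathsf A}
\def\sT{\mathsf T}
\def\sD{\mathsf D}
\def\calC{\mathcal C}
\def\calD{\mathcal D}
\def\calE{\mathcal E}
\def\calH{\mathcal H}
\def\calJ{\mathcal J}
\def\calN{\mathcal N}
\def\calV{\mathcal V}
\def\hPhi{\widehat\Phi}
\def\ve{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
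\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Ideal polyhedra and stable coefficients]{Ideal polyhedra and the growth
of the stable coefficients of the Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a volume formula for the stable coefficients of the colored Jones
polynomial. It holds for every alternating link whose reduced Tait graph $G$ is
a maximal planar graph. The $k$-th stable coefficient grows like
$e^{C\sqrt k}$, in the sense of upper limits, and we compute $C$ exactly from
the largest algebraic volume of an ideal hyperbolic polyhedron with 1-skeleton
$G$. In particular, the stable coefficients determine this volume. We also
obtain a complete radial asymptotic expansion of their generating series at
$q=1$. As a consequence, the tail of an alternating link is neither modular nor
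a product of the usual theta and false theta series as soon as its reduced Tait
graph contains a triangle subdivided into smaller triangles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stable coefficients and hyperbolic volume}

This paper expresses the growth rate of a sequence of quantum link invariants,
the stable coefficients of the colored Jones polynomial, through a hyperbolic
volume; see Theorem~\ref{thm.1} below.

As the color increases, the lowest coefficients of the normalized colored Jones
polynomial of an alternating link become constant. This was conjectured by
Dasbach and Lin \cite{DL1} and proved by Armond \cite{Ar} and by Garoufalidis
and L\^e \cite{GL}. The limit, called the \emph{tail}, is a series
$$
\Phi_G(q)=\sum_{k\ge0}\phi_{G,k}\,q^k\in\BZ[\![q]\!]
$$
that depends only on the reduced Tait graph $G$. The only input from knot theory
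that we need is the following formula of \cite{GL}; see also
\cite[Sec.~3]{GNV}. If $G$ is a simple 2-connected plane graph with $c_1$
vertices and $c_2$ edges, then
\begin{equation}\label{eq.GL}
\Phi_G(q)=(q)_\infty^{c_2}\sum_{a,b}q^{\sum_vb_v}\prod_f(-1)^{l_fa_f}
\frac{q^{\frac12(l_fa_f^2+(l_f-2)a_f)+a_f\sum_{v\in f}b_v
+\frac12\sum_{vv'\in f}b_vb_{v'}}}{\prod_{v\in f}(q)_{a_f+b_v}}\,.
\end{equation}
Here $l_f$ is the number of edges $vv'$ of the face $f$. The sum runs over
integers $a_f$ and $b_v$, with $a=0$ on the unbounded face and $b=0$ at one of
its vertices. As usual $(x;q)_n=\prod_{0\le j<n}(1-q^jx)$, $(q)_n=(q;q)_n$, and
$1/(q)_n=0$ for $n<0$. The series converges for $|q|<1$, and equals
$(q)_\infty$ when $G$ is a triangle.

The coefficients $\phi_{G,1}=c_1-c_2-1$ and $\phi_{G,2}$ were found in
\cite{DL1}. Garoufalidis, Norin and Vuong \cite{GNV} computed $\phi_{G,3}$ and
proposed a combinatorial description of all the $\phi_{G,k}$. Much of the
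interest in these integers comes from geometry: the first few of them bound the
volume of the link complement up to constant factors \cite{DL2,FKP}. This
raises the question of whether the whole sequence encodes some hyperbolic
volume exactly.

For the complete graph $K_4$ the answer was found by Garoufalidis and Zagier
\cite{GZ}. The series $\Phi_{K_4}(q)/(q)_\infty^2$, which they call $G_0(q)$,
oscillates as $q\to1$ with frequency $2v_3$, where $v_3=1.0149\ldots$ is the
volume of the regular ideal tetrahedron. We answer the question for all maximal
planar graphs. These are the graphs whose tails arise from planar trivalent
quantum spin networks \cite{EHL}.

\subsection{The volume of a planar triangulation}

A \emph{triangulation} is a simple plane graph $G$ with $c_1\ge4$ vertices all
of whose faces, including the unbounded one, are triangles. An \emph{ideal
polyhedron of type $G$} assigns to each vertex $v$ a point
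$w_v\in\BP^1(\BC)=\partial\mathbb H^3$, with distinct points for adjacent
vertices. It need not be convex or embedded. After a M\"obius transformation,
all $w_v$ are finite. A face $f$ with vertices $1,2,3$, listed according to the
orientation of the sphere, then has three \emph{shapes}
$$
z_1=\frac{w_3-w_1}{w_2-w_1},\qquad z_2=\frac1{1-z_1},\qquad z_3=1-\frac1{z_1},
$$
one at each corner. The Bloch--Wigner dilogarithm
$D(z)=\im\Li_2(z)+\log|z|\arg(1-z)$ takes the same value $D(z_f)$ on all three.
Define
$$
\vol(w)=\sum_fD(z_f),\qquad\qquad \Vol(G)=\sup_w\,\vol(w)\,.
$$
Thus $\vol(w)$ is the hyperbolic volume enclosed by the polyhedron, counted
with multiplicity. It is M\"obius invariant, changes sign under complex
conjugation, and extends continuously to $(\BP^1)^{c_1}$ away from triple
collisions.

For an edge $e$, the product $X_e$ of the shapes at the two corners opposite to
$e$ is a cross-ratio, and $\log|X_e|$ is the \emph{shear} along $e$. Let $L$ be
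the space of ideal polyhedra of type $G$ modulo M\"obius transformations, and
let $L_0\subset L$ be the set where all shears vanish.

\begin{proposition}\label{prop.max}
{\rm(a)} The function $\vol$ takes finitely many values on $L_0$, and $\Vol(G)$
is one of them.
\newline
{\rm(b)} We have $v_3\le\Vol(G)\le(2c_1-7)v_3$.
\end{proposition}

For convex polyhedra, the relation between maximal volume and vanishing shear
goes back to Rivin \cite{Ri}.

\subsection{A formula for the growth of $\phi_k$}

For a triangulation $G$, set
$$
\hPhi_G(q)=\frac{\Phi_G(q)}{(q)_\infty^{c_1-2}}
=\sum_{k\ge0}\widehat\phi_{G,k}\,q^k,
\qquad\qquad A=\frac{(c_1-2)\pi^2}6\,.
$$

\begin{theorem}\label{thm.1}
For every triangulation $G$ we have
\begin{align*}
\limsup_{k\to\infty}\frac{\log|\widehat\phi_{G,k}|}{\sqrt k}
&=2\sqrt{\Vol(G)}\,,\\
\limsup_{k\to\infty}\frac{\log|\phi_{G,k}|}{\sqrt k}
&=\sqrt{2\sqrt{A^2+4\Vol(G)^2}-2A}\,.
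\end{align*}
\end{theorem}

Since $\phi_{G,1}=5-2c_1$, the stable coefficients determine $\Vol(G)$.
Theorem~\ref{thm.1} follows from a description of $\hPhi_G$ near the unit
circle.

\begin{theorem}\label{thm.2}
Let $G$ be a triangulation.
\newline
{\rm(a)} As $h\to0^+$ there is an asymptotic expansion to all orders
$$
\hPhi_G(e^{-h})\sim\sum_{c\in\vol(L_0)}e^{2ic/h}
\sum_{\mu,l}a_{c,\mu,l}\,h^\mu(\log h)^l,
$$
where the $\mu\ge0$ are rational with bounded denominators and the $l\ge0$ are
bounded integers. The inner sum is nonzero for $c=\pm\Vol(G)$.
\newline
{\rm(b)} If $\zeta$ is a root of unity of order $m$, $y\in\BR$ and
$\lambda=r(1-iy)$, then
$$
\limsup_{r\to\infty}\frac1r\log\big|\hPhi_G(\zeta e^{-1/\lambda})\big|
\le\frac{2\Vol(G)}{m^2}\,|y|\,.
$$
{\rm(c)} For $\zeta=1$, equality holds in {\rm(b)} for every $y$.
\end{theorem}

\subsection{Tails that are not modular}

For $b\ge3$ let $h_b(q)=\sum_{n\in\BZ}\ve_b(n)q^{bn(n+1)/2-n}$, where
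$\ve_b(n)$ is $(-1)^n$ for odd $b$ and $\sgn(n+\frac12)$ for even $b$. Many
tails are products of these theta and false theta series \cite{GL,GV,KO,OS},
and there is numerical evidence that others are not \cite{GV,OS}.
Theorem~\ref{thm.2} gives a local obstruction, which applies to graphs with
faces of any size.

\begin{corollary}\label{cor.1}
Let $G$ be a simple 2-connected plane graph. Suppose that some 3-cycle of $G$
encloses at least one vertex and only triangular faces. Then $\Phi_G(e^{-h})$
has zeros tending to $0$ in every sector $|\arg h|<\ve$. Consequently $\Phi_G$
is not a product of series $h_b$, and no $q^c\Phi_G(q)$ is a weakly holomorphic
modular form on a subgroup of finite index of $\mathrm{SL}_2(\BZ)$.
\end{corollary}

\subsection{The method, and a question}

In Section~\ref{sec.int} we identify $\hPhi_G$ with a 3D index, in the sense of
Dimofte, Gaiotto and Gukov \cite{DGG}, of a ball with boundary $G$. A formula
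of Garoufalidis and Kashaev \cite{GK} turns it into an integral over a torus of
angles. That volumes should govern the asymptotics of the 3D index of a cusped
manifold was predicted in \cite{DGG} and made precise, largely conjecturally,
in \cite{HKS,GW}. The idea of applying stationary phase on a torus of angles is
from \cite{HKS}.

There are two difficulties. First, the maximum of the volume may be degenerate
or attained many times, so its contributions could cancel. A signature
computation in Section~\ref{sec.radial} shows that they all have the same
phase. Second, the integral has critical points at infinity which are not
polyhedra, and whose volumes are not controlled by $\Vol(G)$. In
Section~\ref{sec.growth} we show that the growth of a general integral of this
kind is governed by its critical values, including those at infinity. In
Section~\ref{sec.upper} we introduce parameters that leave the integral
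unchanged, and show that a critical value which does not move with them comes
from a pair of polyhedra.

Both arguments use that the faces are triangles, and we leave the general case
open.

\begin{question}
Which geometric quantity gives the growth rate of $\phi_{G,k}$ when $G$ has
faces with more than three sides?
\end{question}

\section{The volume function}\label{sec.vol}

\subsection{Shapes and cross-ratios}

In this section we set up the symplectic linear algebra of Neumann and Zagier
\cite{NZ} for a triangulation $G$, with edge set $E$ and face set $F$. Corners
are denoted by $\gamma$. When an edge $e$ is given, we number the corners of
its two faces $f,f'$ as $1,2,3$ and $1',2',3'$, starting opposite to $e$ and
following the orientation.

Let $\sA$ be the space of real functions on the corners with sum zero on each
face. It carries the symplectic form $\omega(a,b)=\sum_f(a_2b_1-a_1b_2)$. Let
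$\sA_0\subset\sA$ be the subspace where the sum at each vertex is also zero.
Define $t:\sA\to\BR^E$ by $t_e(a)=a_1+a_{1'}$. Let $\mathsf s_e\in\sA_0$ be
equal to $(0,1,-1)$ on both $f$ and $f'$, and to zero elsewhere, so that
$\omega(\mathsf s_e,a)=t_e(a)$.

The space $\sA_0$ is the cycle space of the vertex--face incidence graph. This
graph is a quadrangulation of the sphere with face boundaries $\mathsf s_e$. So
the $\mathsf s_e$ span $\sA_0$, which has dimension $|E|-1$, and
$\sA_0^\perp=\ker t$. Moreover $\ker t\subset\sA_0$, because
$\sum_{e\ni v}t_e(a)$ is minus the sum of $a$ at $v$. Hence $\omega$ descends
to a symplectic form $\Omega$ on $\sT=t(\sA_0)$, and $\dim\sT=2c_1-6$.

A \emph{shape assignment} is a choice of shapes $z_1,z_2,z_3\in
\BC\setminus\{0,1\}$, related as above, on each face. Write
$z_\gamma=e^{r_\gamma+i\alpha_\gamma}$. Then $r\in\sA$, and the formula
$dD=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z$ gives
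\begin{equation}\label{eq.dD}
d\sum_fD(z_f)=\omega(r,d\alpha)\,.
\end{equation}
By developing the triangles in the plane, we see that a shape assignment comes
from a polyhedron if and only if the shapes at each vertex have product $1$.
The same holds for first order deformations.

\begin{lemma}\label{lem.L}
{\rm(a)} The map $X:L\to(\BC^*)^E$ is a closed embedding.
\newline
{\rm(b)} Let $X\in(\BC^*)^E$. If the equations $z_1z_{1'}=X_e$, $e\in E$, are
solved by three distinct shape assignments, then $X\in L$, and every solution
satisfies $\sum_fD(z_f)=\vol(X)$.
\newline
{\rm(c)} On $L$ the vector $\rho=\log|X|$ lies in $\sT$, and
$d\vol=\Omega(\rho,d\arg X)$. The map $d\log X$ identifies each tangent space
of $L$ with a Lagrangian subspace of $\sT\otimes\BC$.
\end{lemma}

\begin{proof}
Attach to each face a projective line with three points marked by its vertices.
A number $X_e\in\BC^*$ prescribes an isomorphism between the lines of $f$ and
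$f'$ which matches the ends of $e$. A point $X$ comes from a polyhedron exactly
when these isomorphisms have trivial holonomy, and the polyhedron is then a
regular function of $X$. This proves (a). A shape of $f$ is the position of a
fourth point $\infty$ on its line, and $z_1z_{1'}=X_e$ says that the fourth
points match. A M\"obius transformation with three fixed points is trivial,
which proves (b).

For a polyhedron, $r$ and $d\alpha$ lie in $\sA_0$, so \eqref{eq.dD} gives the
formula in (c). Applying $d$ shows that $\im\Omega$ vanishes on the tangent
spaces of $L$. These are complex subspaces of dimension $c_1-3$, hence
Lagrangian.
\end{proof}

\subsection{Proof of Proposition \ref{prop.max}}

The set $L_0=\{\rho=0\}$ is compact and real algebraic, and $d\vol$ vanishes on
it. So $\vol(L_0)$ is finite. Choose a complex structure $\mathsf j$ on $\sT$
such that $\Omega(\mathsf ja,b)$ is an inner product, and let $0<\ve<1$. As
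$\vol$ is bounded and $\rho$ is proper on $L$, the function
$\varphi=\vol-\frac\ve2|\rho|^2$ has a maximum at some $X\in L$. For every
$\xi\in T_XL$ we have
$$
0=d\varphi(\xi)=\im\Omega(\xi_0,\xi),\qquad\text{where}\quad
\xi_0=\rho-i\ve\,\mathsf j\rho\,.
$$
Since $T_XL$ is Lagrangian, it contains $\xi_0$. On a holomorphic disc in $L$
tangent to $\xi_0$, the functions $\rho$ and $\arg X$ are harmonic. Hence the
Laplacian of $\varphi$ at the center is
$$
2\Omega(\re\xi_0,\im\xi_0)-\ve\big(|\re\xi_0|^2+|\im\xi_0|^2\big)
=\ve(1-\ve^2)|\rho|^2 .
$$
This cannot be positive at a maximum, so $X\in L_0$. Thus
$\vol-\frac\ve2|\rho|^2\le\max_{L_0}\vol$ on $L$, and (a) follows as
$\ve\to0$.

For the upper bound in (b), send one vertex to infinity. At most $2c_1-7$ faces
then contribute, each at most $v_3$. For the lower bound, fix a face. Put its
vertices at $0,1,e^{i\pi/3}$ and all other vertices at distinct real points,
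which we multiply by a factor tending to infinity. The shapes of every other
face tend to $\BR\cup\{\infty\}$, so $\vol\to v_3$.
\qed

\section{An integral formula for $\Phi_G(q)$}\label{sec.int}

\subsection{A review of the tetrahedron index}

Write $q=p^2$, and fix a value of $\log p$. For $n\in\BZ^3$ define
$$
J(n)=(q)_\infty\sum_{a\in\BZ}(-1)^a
\frac{q^{(3a^2+a)/2+a(n_1+n_2+n_3)}\,p^{n_1n_2+n_2n_3+n_3n_1}}
{(q)_{a+n_1}(q)_{a+n_2}(q)_{a+n_3}}\,.
$$
For a bounded triangular face $f$, the sum over $a_f$ in \eqref{eq.GL} is
$J(b|_f)/(q)_\infty$. The function $J$ is symmetric, and
$J(n+\mathbf 1)=-p^{-1}J(n)$ for $\mathbf 1=(1,1,1)$. It is the tetrahedron
index of \cite{DGG}:
$$
J(e,0,-m)=I_\Delta(m,e)=\sum_n(-1)^n
\frac{q^{n(n+1)/2-(n+e/2)m}}{(q)_n(q)_{n+e}}\,.
$$
To see this, insert the $q$-Vandermonde identity
$\frac1{(q)_n(q)_{n+e}}=\sum_a\frac{q^{a(a+e)}}{(q)_a(q)_{a+e}(q)_{n-a}}$ and
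sum over $n$ by Euler's formula.

We use three known identities; see \cite[Secs.~2.2, 2.3]{GK} and
\cite[Thm.~3.7]{Ga}. First, for $0<|x|<1$,
\begin{equation}\label{eq.J1}
\sum_{e\in\BZ}J(e,0,n)\,x^e=\frac{(p^{2+n}/x;q)_\infty}{(p^nx;q)_\infty}\,.
\end{equation}
Second, if $u_1u_2u_3=-p$ and all $|u_i|<1$, then
\begin{equation}\label{eq.J2}
\sum_{n\in\BZ^3/\BZ\mathbf 1}J(n)\,u^n
=\frac{(p;p)_\infty^2}{(q)_\infty}\,g_p(u_1)g_p(u_2)g_p(u_3),
\qquad g_p(u)=\frac{(-p/u;p)_\infty}{(u;p)_\infty}\,.
\end{equation}
Third, for $x,y\in\BZ^3$ we have the pentagon identity
\begin{equation}\label{eq.J3}
\sum_{n\in\BZ}q^n\prod_{i<j}J(n,x_i+y_j,x_j+y_i)=J(x)J(y)\,.
\end{equation}

\begin{lemma}\label{lem.norm}
Fix positive numbers $\beta_1,\beta_2,\beta_3$ with sum $1$, and let
$\|J\|_\beta=\sum_{n\in\BZ^3/\BZ\mathbf 1}|p^{\beta\cdot n}J(n)|$.
\newline
{\rm(a)} We have
$\|J\|_\beta\le C(1-|p|)^{-2}\exp\sum_{l\ge1}\frac{2|p|^l}{l\,|1-q^l|}$.
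\newline
{\rm(b)} If $p$ tends radially to a root of unity, then
$\|J\|_\beta=O((1-|p|)^{-C})$ for some $C$.
\end{lemma}

\begin{proof}
For $n\ge0$ and $x=pe^{i\vartheta}$, the logarithm of the right side of
\eqref{eq.J1} is $\sum_l2i\sin(l\vartheta)\,p^{l(n+1)}/(l(1-q^l))$. Hence
$|J(e,0,n)|\le N|p|^{-e}$, where
$$
\log N=\sup_{n\ge0}\sum_{l\ge1}\frac2l\Big|\im\frac{p^{l(n+1)}}{1-q^l}\Big|\,.
$$
By symmetry, $|J(n)|\le N|p|^{-\min n_i}$ for all $n\in\BZ^3$. Therefore
$\|J\|_\beta\le CN(1-|p|)^{-2}$, which gives (a). If $q$ lies on the radius
through a root of unity of order $m$, the terms of $\log N$ with $m\mid l$
vanish and the others are $O(|p|^l/l)$. This gives (b).
\end{proof}

\subsection{A state sum for $\hPhi_G(q)$}

Draw the triangulation $G$ with straight edges. Let $f_0$ be the unbounded
face, with vertices $o,o',o''$. After a perturbation and a projective
transformation that moves $o$ far away, no two vertices are collinear with $o$,
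and $o$ lies outside the circumcircle of every face not containing it. Let
$\pi\beta_\gamma$ be the angle of the drawing at the corner $\gamma$; for $f_0$
we use the interior angles of the outer triangle. Given integers $k_e$ on the
edges and $b_v$ on the vertices, set
$$
J_f(k,b)=p^{\beta\cdot n}J(n),\qquad n_\gamma=b_v+k_e\,.
$$
Here $\gamma$ runs over the corners of $f$, $v$ is the vertex of $\gamma$, and
$e$ is the edge opposite to $\gamma$.

\begin{proposition}\label{prop.psi}
{\rm(a)} There is a function $\psi:\BZ^E\to\BC$, bounded by a fixed finite
product of norms $\|J\|_{\beta'}$, such that
\begin{equation}\label{eq.psi}
\sum_{(b_v)_{v\notin f_0}}\ \prod_{f\ne f_0}J_f(k,b)=J_{f_0}(k,b)\,\psi(k)\,.
\end{equation}
{\rm(b)} We have $\psi(0)=\hPhi_G(q)$. If $G''$ is obtained from a simple
2-connected plane graph $G'$ by filling a bounded triangular face with $G$,
then $\Phi_{G''}=\Phi_{G'}\Phi_G/(q)_\infty$.
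\end{proposition}

\begin{proof}
Let $T$ be a triangulated 3-ball without interior vertices, equipped with a
strict angle structure. This means that the three pairs of opposite edges of
each tetrahedron carry positive angles $\pi\beta_i$ with sum $\pi$, and that
the angles around each interior edge add up to $2\pi$. Label the edges by
integers. Give a tetrahedron the weight $p^{\beta\cdot n}J(n)$, where $n_i$ is
the sum of the labels on its $i$-th pair. Let $Z_T$ be the sum, over the labels
of the interior edges, of the product of the weights.

If all differences $n_i-n_j$ vanish, then the label of each edge $vv'$ is
$x_v+x_{v'}$ for some function $x$ on the vertices. Such a labeling is
determined by its boundary values. So distinct terms of $Z_T$ have distinct
differences, and $Z_T$ converges absolutely and is bounded by the product of
the norms $\|J\|_\beta$. The angles contribute the factor $q^k$ for an interior
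edge with label $k$. By \eqref{eq.J3}, $Z_T$ is unchanged by a 2--3 move
between two such triangulations that preserves the total angles at the boundary
edges.

The left side of \eqref{eq.psi} is $Z_T$ for the ball formed by the ideal
tetrahedra $\infty*f$, $f\ne f_0$, in the upper half-space over our drawing.
Let $\Gamma$ be an edge path from $o'$ to $o''$, avoiding $o$, that meets each
ray from $o$ at most once. Define $T_\Gamma$ to consist of the tetrahedra
\begin{itemize}
\item $\infty*f$, for the faces $f$ behind $\Gamma$ as seen from $o$;
\item $\infty*o*e$, for the edges $e$ of $\Gamma$;
\item $o*f$, for the faces $f$ in front of $\Gamma$ that do not contain $o$.
\end{itemize}
When $\Gamma$ runs through all neighbors of $o$, this is $T$.

Unless $\Gamma=o'o''$, some face behind $\Gamma$ has all its front sides on
$\Gamma$. Otherwise the face behind each edge of $\Gamma$ would have a second
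front side off $\Gamma$, attached at one end of that edge. This end cannot be
$o'$ or $o''$, so two consecutive edges would select their common end, and
their faces would overlap.

Push $\Gamma$ across such a face. This is a 2--3 move if the face has one front
side, and a 3--2 move if it has two. By the condition on circumcircles, the
move retriangulates a convex ideal bipyramid. So the dihedral angles remain a
strict angle structure, with the same total angles on the boundary. We end with
$\Gamma=o'o''$. Then $T_\Gamma$ is the union of $\infty*f_0$ and of the cone
$T'$ from $o$, which is a ball with boundary $G$. Part (a) follows with
$\psi=Z_{T'}$.

For $k=0$, Equation~\eqref{eq.psi} reads
$\sum q^{\sum_{v\notin f_0}b_v}\prod_{f\ne f_0}J(b|_f)=J(b|_{f_0})\psi(0)$. The
convergence is locally uniform in $p$, so this also holds coefficientwise.
Filling a face with $G$ adds $3(c_1-3)$ edges and $2(c_1-3)$ faces. Hence
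\eqref{eq.GL} gives $\Phi_{G''}=\Phi_{G'}\,(q)_\infty^{c_1-3}\psi(0)$. Taking a
triangle for $G'$ identifies $\psi(0)$, and (b) follows.
\end{proof}

The case $G=G'=K_4$ of part (b) is the identity asked for in
\cite[Sec.~1.4]{GNV}.

\subsection{The torus of angles}

Let $\BA$ be the set of functions $\alpha$ from the corners to $\BR/2\pi\BZ$
with sum $\pi$ on each face and sum $0$ at each vertex. It is a translate of a
torus with Lie algebra $\sA_0$, and we give it the invariant probability
measure. The formula $t_e=\alpha_1+\alpha_{1'}$ defines a map
$t:\BA\to(\BR/2\pi\BZ)^E$. Let $K_f(\alpha)$ be the function \eqref{eq.J2} at
$u_\gamma=p^{\beta_\gamma}e^{i\alpha_\gamma}$, $\gamma\in f$. Set
$$
K_f^*=K_f\quad(f\ne f_0),\qquad\qquad K^*_{f_0}(\alpha)=1/K_{f_0}(-\alpha)\,.
$$
For a smooth function $\chi(t)=\sum_k\hat\chi(k)e^{-ik\cdot t}$ on
$(\BR/2\pi\BZ)^E$, define
$$
\langle\chi\rangle=\sum_{k\in\BZ^E}\hat\chi(k)\,\psi(k)\,.
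$$
In particular, $\langle1\rangle=\hPhi_G(q)$.

\begin{lemma}\label{lem.int}
Let $\chi_0$ be any continuous function of the angles of $f_0$ with mean $1$.
Then
\begin{equation}\label{eq.int}
\langle\chi\rangle=\int_\BA\chi(t(\alpha))\,\chi_0(\alpha)\prod_{f\in F}
K^*_f(\alpha)\,d\alpha\,.
\end{equation}
\end{lemma}

\begin{proof}
We show that for arbitrary $\chi_0$ the integral is $\langle\chi\rangle$ times
the mean of $\chi_0$. By density we may take $\chi=e^{-ik\cdot t}$ and
$\chi_0=K_{f_0}(-\alpha)e^{in\cdot\alpha}$, whose mean is
$p^{\beta\cdot n}J(n)$. Expand the other $K_f$ in Fourier series. The character
$\prod_\gamma e^{i(n_\gamma-k_e)\alpha_\gamma}$ has nonzero integral exactly
when $n_\gamma-k_e=a_f+b_v$ for some integers $a_f,b_v$. We can make
$a_{f_0}=0$ by shifting $b$, and the other $a_f$ zero by the choice of
representatives modulo $\mathbf 1$. The character then equals $1$, and we
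obtain the left side of \eqref{eq.psi}.
\end{proof}

The angles of $f_0$ record the position of the point $\infty$ relative to the
polyhedron. The freedom in $\chi_0$ will allow us to keep this point in general
position.

\section{The radial limit}\label{sec.radial}

\subsection{The kernel of one face}

In this section $q=e^{-h}$ and $p=e^{-h/2}$, with $h\to0^+$. A \emph{symbol} is
a function with an asymptotic expansion in nonnegative integer powers of $h$,
locally uniformly with all derivatives. By the Euler--Maclaurin formula
\cite{Za}, for $x\notin[1,\infty)$,
\begin{equation}\label{eq.EM}
(q^\mu x;q)_\infty=e^{-\Li_2(x)/h}(1-x)^{1/2-\mu}\cdot
(\text{a symbol with leading term }1)\,.
\end{equation}
Call the angles of a face \emph{Euclidean} if they are the arguments of nonreal
shapes $z_1,z_2,z_3$. They then determine these shapes, and we set
$\ve_f=\sgn\im z_1$.

\begin{lemma}\label{lem.K}
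{\rm(a)} On the set of Euclidean angles, $K_f^*$ equals
$h^{\mp1/2}e^{i\pi\ve_f/4}e^{2iD(z_f)/h}$ times a symbol with positive leading
term. The lower sign is for $f=f_0$.
\newline
{\rm(b)} Let $\alpha_1\notin\pi\BZ$ and write
$K_f=\sum_nK_{f,n}(\alpha_1)e^{in\alpha_2}$. For
$\eta\in C_c^\infty(0,\infty)$, the sum
$\sum_n\eta(p^n)K_{f,n}(\alpha_1)e^{in\alpha_2}$ is $O(h^\infty)$, locally
uniformly off the set of Euclidean angles with $|z_1|\in\operatorname{supp}\eta$.
\end{lemma}

\begin{proof}
For $0<\alpha<\pi$, Equation \eqref{eq.EM} shows that $g_p(p^\beta e^{i\alpha})$
has leading term
$$
\exp\Big(\frac{\pi^2/2-\pi\alpha+iD(e^{2i\alpha})}h\Big)
(2e^{-i\pi/2}\sin\alpha)^{\beta-1/2} .
$$
The prefactor in \eqref{eq.J2} is $\sqrt{8\pi/h}\,e^{-\pi^2/(2h)}$ to all
orders, and $\sum_iD(e^{2i\alpha_i})=2D(z_f)$. This gives (a) for $K_f$ when
$\ve_f=1$. The other cases follow from $K_f(-\alpha)=\overline{K_f(\alpha)}$.

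For (b), put $z=p^ne^{i\alpha_1}$. By \eqref{eq.J1},
$K_{f,n}=|z|^{\beta_2}(p^{2-\beta_1}\bar z;q)_\infty/(p^{\beta_1}z;q)_\infty$,
which is $e^{2i\im\Li_2(z)/h}$ times a symbol. The derivative in $n$ of the
total phase is $\alpha_2+\arg(1-z)$. It lies in $2\pi\BZ$ only when the angles
are Euclidean with $z_1=z$. Now apply Poisson summation and integrate by parts.
\end{proof}

\subsection{Localization}

The point of the next lemma is that its leading amplitude carries no phase
factor.

\begin{lemma}\label{lem.loc}
Let $t^0\in(\BR/2\pi\BZ)^E$ and $X^0=e^{it^0}$. There is a neighborhood $O$ of
$t^0$ with the following properties for all $\chi\in C_c^\infty(O)$.
\newline
{\rm(a)} If $X^0\notin L$, then $O$ is disjoint from $\arg L_0$ and
$\langle\chi\rangle=O(h^\infty)$.
\newline
{\rm(b)} If $X^0\in L$, there is a real analytic submanifold $\Lambda\subset L$,
independent of $\chi$, such that
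$$
\langle\chi\rangle\sim\sum_{j\ge0}h^j\int_\Lambda e^{2i\vol/h}\,a_j\,.
$$
The manifold $\Lambda$ contains $L_0(O)=\{X\in L_0:\arg X\in O\}$, and the
critical points of $\vol|_\Lambda$ lie in $L_0$. The $a_j$ are smooth densities
with compact support in $\{\arg X\in O\}$. Finally $a_0=\chi(\arg X)\,a$, where
$a\ge0$ is independent of $\chi$ and positive on $L_0(O)$.
\end{lemma}

\begin{proof}
{\bf Step 1}: \emph{Cutoffs.} Choose a spanning tree of the dual graph, rooted
at $f_0$. A shape of $f_0$ determines shapes of all faces through the equations
$z_1z_{1'}=X_e^0$ along the tree. Each of them is a M\"obius function of the
first, so we may choose them all nonreal. Let $\alpha^0$ be their angles. Take
$\chi_0\ge0$ smooth and supported near $\alpha^0|_{f_0}$.

We claim that, up to $O(h^\infty)$, we may multiply each $K_f$, $f\ne f_0$, in
\eqref{eq.int} by a cutoff $\varphi_f\ge0$ supported near $\alpha^0|_f$. The
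supports can be made arbitrarily small by shrinking $O$ and the support of
$\chi_0$. Note that $K_f=O(h^{-C})$ everywhere, by Lemma~\ref{lem.norm}.

Suppose that $f$ already has a cutoff, and let $f'$ be the next face in the
tree, across $e$. On the support of the integrand, $e^{it_e}/z_1$ lies in a
small compact set of nonreal numbers. Choose $\eta$ with small support and
equal to $1$ near the moduli of these numbers. Choose $\varphi_{f'}$ equal to
$1$ near all Euclidean angles for which $\alpha_{1'}$ is the argument of one of
these numbers and $|z_{1'}|\in\operatorname{supp}\eta$.

Integrate first over the circles in $\BA$ in the direction $\mathsf s_e$. Along
them $\alpha_2$ and $\alpha_{2'}$ move at unit speed, while $\alpha_1$,
$\alpha_{1'}$ and the angles of all other faces are fixed. By
Lemma~\ref{lem.K}(a) and \eqref{eq.dD}, the factor $K_f^*$ oscillates with
frequency $-2h^{-1}\log|z_1|$. Integration by parts shows that only the modes
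$K_{f',n}$ with $p^n$ close to $1/|z_1|$ contribute, so we may insert
$\eta(p^n)$. Since $\alpha_{1'}=t_e-\alpha_1$, Lemma~\ref{lem.K}(b) now lets us
insert $\varphi_{f'}$. The same integration by parts then removes $\eta(p^n)$.
This proves the claim.

Let $\calV(\alpha)=\sum_fD(z_f)$, defined on Euclidean angles. We have shown
that
\begin{equation}\label{eq.osc}
\langle\chi\rangle=h^{1-|F|/2}\,e^{i\pi\sum\ve_f/4}\int_\BA
e^{2i\calV/h}\,\chi(t)\,\chi_0\prod_{f\ne f_0}\varphi_f\cdot b\;d\alpha
+O(h^\infty),
\end{equation}
where $b$ is a symbol with positive leading term. By construction, all
$\varphi_f$ equal $1$ at the angles of a polyhedron in $L_0(O)$ whenever its
angles on $f_0$ lie in the support of $\chi_0$.

By \eqref{eq.dD}, a point of $\BA$ is critical for $\calV$ exactly when
$r\in\sA_0^\perp=\ker t$. This says that its shapes come from a polyhedron in
$L_0$. Part (a) follows by nonstationary phase.

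\smallskip
{\bf Step 2}: \emph{A choice of directions.} Let $X^0\in L$. Real Lagrangian
subspaces are Zariski dense among complex ones, so there is a Lagrangian
subspace $Y\subset\sT$ with $Y_\BC\cap T_{X^0}L=0$. Then $\log X\bmod Y_\BC$ is
a holomorphic chart of $L$ near $X^0$. In this chart let
$\Lambda=\{\rho\in Y\}$. It has the real coordinates $\arg X\bmod Y$. Since
$\Omega$ pairs $Y$ perfectly with $\sT/Y$, Lemma~\ref{lem.L}(c) shows that
$\vol|_\Lambda$ is critical only where $\rho=0$.

The subspace $S=\{a\in\sA_0:t(a)\in Y\}$ is Lagrangian in $\sA$, so it has
dimension $|F|$. A point of $\BA$ near $\alpha^0$ is critical for $\calV$ in
the directions of $S$ exactly when $r\in S$. This says that its shapes come
from a polyhedron in $\Lambda$.

\smallskip
{\bf Step 3}: \emph{The signature.} Let $\calJ:\sA\to\sA$ be the derivative of
$\alpha\mapsto r$ at $\alpha^0$. The vectors $\calJ a+ia$ are the first order
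variations of $\log z$. They form a complex vector space, so $\calJ^2=-1$. By
\eqref{eq.dD}, the Hessian of $\calV$ on $\sA$ is
$\calH(a,b)=\omega(\calJ a,b)$. Since $\calH$ is symmetric, $\calJ$ is an
isometry of $\calH$. The $\calH$-orthogonal complement of $S$ is $\calJ S$. The
signature of a nondegenerate form is the sum of its signatures on any subspace
and on the orthogonal complement. Therefore
$$
\sgn\calH|_S=\tfrac12\sgn\calH=-\sum_f\ve_f\,.
$$
The last equality holds because the volume of a positively oriented ideal
tetrahedron has negative definite Hessian in its angles \cite{Ri}.

The kernel of $\calH|_S$ is $S\cap\calJ S$. For $a$ in this kernel,
$\calJ a+ia$ is a first order deformation of the polyhedron whose image in
$T_{X^0}L$ lies in $Y_\BC$, and hence vanishes. So the kernel consists of the
infinitesimal M\"obius transformations modulo similarities. It maps
isomorphically onto the variations of the angles of $f_0$. Thus $\calH$ is
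nondegenerate, of signature $-\sum\ve_f$, on the subspace $S'\subset S$ of
dimension $|F|-2$ that fixes those angles.

Apply stationary phase with parameters to \eqref{eq.osc} in the directions of
$S'$. It produces the factor $h^{|F|/2-1}e^{-i\pi\sum\ve_f/4}$, which cancels
the prefactor. The remaining variables are $t\bmod Y$ and the angles of $f_0$.
The critical value is the volume of the point of $\Lambda$ with coordinates
$t\bmod Y$. Integrating over the angles of $f_0$ gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm.2}(a)}

We use the following consequence of resolution of singularities
\cite[Ch.~7]{AGV}. An oscillatory integral with real analytic phase and smooth
compactly supported amplitude has an expansion of the stated form, indexed by
the critical values. Near each critical value, the distribution function of the
phase with respect to the amplitude has an expansion in powers and logarithms.
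The first expansion is obtained from the second by termwise Fourier transform.

Cover $(\BR/2\pi\BZ)^E$ by finitely many sets $O_i$ as in Lemma~\ref{lem.loc},
and write $\hPhi_G=\sum\langle\chi_i\rangle$ for a subordinate partition of
unity $\chi_i\ge0$. This gives the expansion.

It remains to prove nonvanishing, and by conjugation we may take $c=\Vol(G)$.
Consider the compact sets $K\subset\Lambda_i\cap\{\arg X\in O_i\}$, for all
$i$. Let $\mu_0$ be the supremum of the $\mu\ge0$ such that for each of them
the measure of $K\cap\{\vol\ge c-s\}$ is $O(s^\mu)$ as $s\to0^+$. By
Proposition~\ref{prop.max}(a), $\mu_0$ is finite. Choose $i$ and $K$ for which
the bound fails with $\mu=\mu_0+\frac12$, and choose the partition of unity
with $\chi_i>0$ on $\arg K$.

The points of $K$ with $\vol=c$ are critical on $\Lambda_i$, so $a_0$ is
positive near them. All the densities $a_0$ are nonnegative. Hence their total
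mass on $\{\vol\ge c-s\}$ is asymptotic to $Cs^\mu|\log s|^l$, with $C>0$ and
$\mu\le\mu_0+\frac12$. Their contribution to the coefficient of $e^{2ic/h}$
therefore begins with $C\,\Gamma(\mu+1)(h/2i)^\mu|\log h|^l$. The terms with
$j\ge1$ contribute only powers of $h$ with exponent at least $\mu_0+1$, and
cannot cancel it.
\qed

\section{The growth of integrals of $q$-Pochhammer symbols}\label{sec.growth}

Let $f$ be holomorphic for $\re\lambda>0$, and of exponential type as
$\lambda\to\infty$ in each closed subsector. Its \emph{indicator} is
$$
H_f(y)=\limsup_{r\to\infty}\frac1r\log|f(r(1-iy))|\,.
$$
For example, $e^{\lambda W}$ has indicator $\re W+y\im W$. By the
Phragm\'en--Lindel\"of principle, $H_f$ is either identically $-\infty$ or
finite and convex, and the upper bound it expresses is locally uniform in $y$
\cite[Lect.~8]{Le}. We call its one-sided derivatives its \emph{slopes}. In
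this section we locate the slopes for a general class of integrals.

\subsection{Critical points at infinity}

Put $Q=e^{-1/\lambda}$ and $\theta(u)=\sum_{k\in\BZ}Q^{k(k-1)/2}u^k$. Fix a
finite set $\calN\sqcup\calD$. For each of its elements $j$, fix a real number
$\mu_j$ and a monomial
$$
u_j=\varpi_j\,x^{m_j}s^{n_j},\qquad x\in(\BC^*)^d,\quad s\in(\BC^*)^{d'},
$$
where $\varpi_j$ is a root of unity. Assume that $\mu_j>0$ for $j\in\calD$, and
that the vectors $m_j$, $j\in\calN$, span $\BQ^d$. For $s$ in the unit torus
define
\begin{equation}\label{eq.I}
I(s,\lambda)=\int_{|x_i|=1}
\frac{\prod_{j\in\calN}\theta(Q^{\mu_j}u_j)}
{\prod_{j\in\calD}(Q^{\mu_j}u_j;Q)_\infty}\,\prod_i\frac{dx_i}{2\pi ix_i}\,.
\end{equation}

Let $\mathcal U$ be the variety with coordinates $x$, $s$ and
$\zeta_j\in\BC\setminus\{0,1\}$, $j\in\calD$. Set $\eta_j=u_j$ for $j\in\calN$,
and $\eta_j=(1-\zeta_j)^{-1}$ for $j\in\calD$. On $\mathcal U$ define
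$$
\nu_j=\zeta_j/u_j,\qquad P_i=\prod_j\eta_j^{m_{ji}},\qquad
R_l=\prod_j\eta_j^{n_{jl}},\qquad \sD=\sum_{j\in\calD}D(\zeta_j)\,.
$$
The saddle point equations of \eqref{eq.I} are $\nu_j=P_i=1$. Choose a smooth
compactification $\overline{\mathcal U}$, with simple normal crossing boundary,
on which the coordinates and the functions $u_j,\nu_j,P_i,R_l$ extend to maps
to $\BP^1$. Then $\sD$ extends continuously. Let
$$
Z=\{\nu_j=1,\ P_i=1,\ s\in(\BC^*)^{d'}\}\subset\overline{\mathcal U},
$$
and let $\Sigma(s)$ be the set of values of $\sD$ on the fiber of $Z$ over $s$.
It is compact. Partition $Z$ into finitely many smooth irreducible
\emph{strata}, each of which is contained in or disjoint from each boundary
component. A stratum is \emph{dominant} if its image under $s$ is dense.

The next lemma adapts the use of tame symbols in \cite{CCGLS}.

\begin{lemma}\label{lem.Z}
{\rm(a)} If a sequence in $\mathcal U$ with constant $s$ converges to a point
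of $Z$, then, with arguments taken near $0$,
$$
\calE:=\sum_i\log|x_i|\arg P_i+\sum_{j\in\calD}\log|1-\zeta_j|\arg\nu_j
\longrightarrow0\,.
$$
{\rm(b)} On a dominant stratum the $R_l$ are finite and nonzero, and
$$
\sum_ld\log s_l\wedge d\log R_l=0,\qquad
d\sD=\sum_l\big(\log|R_l|\,d\arg s_l-\log|s_l|\,d\arg R_l\big)\,.
$$
\end{lemma}

\begin{proof}
In the exterior square of the group of units of $\mathcal U$ we have, modulo
torsion,
\begin{equation}\label{eq.wedge}
\sum_{j\in\calD}\zeta_j\wedge\eta_j=\sum_{j\in\calD}\nu_j\wedge\eta_j
+\sum_ix_i\wedge P_i+\sum_ls_l\wedge R_l\,.
\end{equation}
Let $\Delta$ be a boundary component that meets $Z$, with local equation
$\delta_\Delta$. The functions $\nu_j,P_i,s_l$ have order zero along $\Delta$.
Put $\Pi_\Delta=\prod P_i^{\ord_\Delta x_i}\prod\nu_j^{-\ord_\Delta\eta_j}$. The
tame symbol of the left side of \eqref{eq.wedge} is $\pm1$. Hence
\begin{equation}\label{eq.tame}
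\Pi_\Delta\prod_ls_l^{-\ord_\Delta R_l}\quad\text{is constant on }\Delta\,.
\end{equation}
For the sequence in (a) and each $\Delta$ through its limit, this gives
$\Pi_\Delta=1+O(\delta_\Delta)$. Therefore
$\calE=\sum_\Delta\log|\delta_\Delta|\arg\Pi_\Delta+o(1)\to0$.

If $\Delta$ contains a dominant stratum, then $\Pi_\Delta=1$ on it, and
\eqref{eq.tame} forces $\ord_\Delta R_l=0$. So $R_l$ is finite and nonzero on
the stratum. Locally each unit $g$ of $\mathcal U$ is a monomial in the
$\delta_\Delta$ times a nonvanishing function. Let $g^0$ be the restriction of
that function to the stratum. The map $g\mapsto g^0$ is multiplicative, so
\eqref{eq.wedge} gives $\sum\zeta_j^0\wedge\eta_j^0=\sum s_l\wedge R_l$. If
$\zeta_j$ is $0$, $1$ or $\infty$ on the stratum, then $\eta_j^0=1$,
$\zeta_j^0=1$ or $\zeta_j^0\eta_j^0=-1$. In these cases the $j$-th term is
torsion and $D(\zeta_j)=0$. The two formulas now follow by sending
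$g\wedge g'$ to $d\log g\wedge d\log g'$ and to
$\log|g'|\,d\arg g-\log|g|\,d\arg g'$.
\end{proof}

\subsection{The slopes of the indicator}

\begin{proposition}\label{prop.slope}
Every slope of the indicator of $I(s,\cdot)$ belongs to $\Sigma(s)$.
\end{proposition}

\begin{proof}
We remove the poles of the integrand by adding variables, and then deform the
contour by a gradient flow, as in \cite{Ph}. Let $H$ be the indicator. Since
$\Sigma(s)$ is closed, it suffices to treat the right derivative $\sigma$ of
$H$ at a point $y_0$. Suppose that $[\sigma-2\delta,\sigma+2\delta]$ misses
$\Sigma(s)$ for some $\delta>0$. Put $C_0=|\calD|\pi^2/6$. We use large
constants $C_1,\varrho,\varrho',y_1,M$, chosen in this order.

\smallskip
{\bf Step 1}: \emph{Unfolding.} Write $u_j=e^{-\xi_j}$. By Poisson summation,
$$
\theta(Q^\mu e^{-\xi})=\sqrt{2\pi\lambda}\sum_{n\in\BZ}
\exp\frac\lambda2\Big(\xi+2\pi in+\frac{\mu-1/2}\lambda\Big)^2 .
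$$
So $I$ unfolds into a sum of integrals over $\log x\in i\BR^d$. In each of them
the $\xi_j$ are affine functions of $\log x$, and each theta function is
replaced by one Gaussian. The part where
$\sum_{j\in\calN}|\xi_j|^2>\varrho^2$ has indicator smaller than $H(y_0)$ at
$y_0$, if $\varrho$ is large. What remains is a finite sum of integrals over
compact ellipsoids.

\smallskip
{\bf Step 2}: \emph{Removing the poles.} Put $\xi^{(n)}=\xi-2\pi in$ and
$$
w(\xi,\tau)=\Xi(\xi)+\sum_{|n|\le M}\big(\xi^{(n)}\tau_n-e^{\tau_n}\big)\,.
$$
Here $\Xi$ is defined by requiring $w=\Li_2(e^{-\xi})$ when $\re\xi>0$ and
$\tau_n=\Log\xi^{(n)}$. Then $e^{\Xi'(\xi)}\prod_n\xi^{(n)}=1-e^{-\xi}$, so
$\Xi$ extends holomorphically to $|\xi|<2\pi M$. Define $B$ by
$$
\frac1{(Q^\mu e^{-\xi};Q)_\infty}=B(\xi,\lambda)\,e^{\lambda\Xi(\xi)}
\prod_{|n|\le M}\lambda^{-\lambda\xi^{(n)}-\mu}\,\Gamma(\lambda\xi^{(n)}+\mu)\,.
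$$
If $M$ is large, then $B$ is holomorphic and $O(|\lambda|^C)$ for
$|\xi|\le\varrho'$ and large $\lambda=r(1-iy)$ with $|y|\le y_1$. Indeed, for
bounded $\xi$ with $\re\xi\ge1$ this follows from Stirling's formula and
$-\log(x;Q)_\infty=\sum_lx^l/(l(1-Q^l))$. The functional equations give
$B(\xi+1/\lambda,\lambda)/B(\xi,\lambda)=1+O(1/\lambda)$, and $O(|\lambda|)$
such steps lead from the disc to $\re\xi\ge1$ without leaving $|\xi|<\pi M$.

For imaginary $\xi$ we now substitute
$$
\lambda^{-\lambda\xi-\mu}\,\Gamma(\lambda\xi+\mu)
=\int e^{\lambda(\xi\tau-e^\tau)+\mu\tau}\,d\tau\,.
$$
If $\im\xi>0$, we let $\tau-\Log\xi$ run along the ray from $(-1+iy_1)\infty$
to $0$, then straight to $(1-i)\pi/2$, and then horizontally to $+\infty$. If
$\im\xi<0$ we use the conjugate path, and if $\xi=0$ we let $\tau$ run over
$\BR$. These contours are graphs over $\re\tau$ that vary continuously with
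$\xi$. On each of them, $\re(\xi\tau-e^\tau)$ is at most
$\re(\xi\Log\xi-\xi)$. For $|y|\le y_1$ the integrand decays exponentially in
$|\tau|$, uniformly for bounded $\xi$.

Thus each remaining integral has the form
\begin{equation}\label{eq.expint}
\int_\calC e^{\lambda W}\,b\,\prod_{j,n}e^{\mu_j\tau_{j,n}}\;d\log x\,d\tau,
\qquad W=\sum_{j\in\calN}\frac{\xi_j^2}2+\sum_{j\in\calD}w(\xi_j,\tau_j)\,,
\end{equation}
where $b$ is holomorphic and $O(|\lambda|^C)$ as long as all
$|\xi_j|\le\varrho'$. We have $\re W\le C_0$ on the chain $\calC$. On its
boundary, $\re W\le C_0-\varrho^2/2<-C_1-1$. The chain is definable in the
o-minimal structure $\BR_{\exp}$ \cite{DM}, so it has polynomial volume growth
by the Cauchy--Crofton formula.

\smallskip
{\bf Step 3}: \emph{A bound for the gradient.} Let $\|dW\|$ be the sum of the
moduli of the partial derivatives in $\log x_i$ and $\tau_{j,n}$. We claim that
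there is $\ve_0>0$, independent of all the large constants, such that
\begin{equation}\label{eq.PS}
\|dW\|\ge\ve_0\qquad\text{whenever}\quad|\im W-\sigma|\le2\delta
\quad\text{and all}\quad|\xi_j|<2\pi M\,.
\end{equation}
Suppose that $\ve=\|dW\|$ is small at some point. Fix $j\in\calD$, drop it from
the notation, and put $\ve_n=e^{\tau_n}-\xi^{(n)}$, so that
$\sum|\ve_n|\le\ve$. Let $\zeta=e^{-\xi-\ve_n}$ if $|\xi^{(n)}|<1$ for some
$n$, and $\zeta=e^{-\xi}$ otherwise. Then $\zeta\ne0,1$ and, with absolute
constants,
\begin{align*}
\partial_\xi w&\equiv\log(1-\zeta)+O\big(\ve/(1+|\re\xi|)\big)\pmod{2\pi i},\\
\im w-\re\xi\,\im\partial_\xi w&=D(\zeta)+\log|1-\zeta|\arg\nu+O(\ve)\,.
\end{align*}
To verify this, note that both formulas are exact when all $\ve_n$ vanish. The
variable $\tau_n$ enters the left sides through the terms $\tau_n$ and
$\im\xi^{(n)}\re\tau_n-\im e^{\tau_n}$. If $|\xi^{(n)}|\ge1$, moving $\tau_n$
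to the nearest logarithm of $\xi^{(n)}$ changes these terms by
$O(|\ve_n/\xi^{(n)}|)$ and $O(|\ve_n|)$. After these substitutions the left
sides do not depend on $M$. If an index with $|\xi^{(n)}|<1$ remains, move
$\xi$ to $\xi+\ve_n$. Up to $O(\ve)$ this produces the term
$\log|1-\zeta|\arg\nu$, because $\arg\nu=-\im\ve_n$ and
$\re\tau_n=\log|1-\zeta|+O(1)$.

We have $\partial W/\partial\log x=-\sum_jm_j\partial_{\xi_j}W$ and
$\re\xi_j=-m_j\cdot\log|x|$. Summing over $j$, we obtain a point of
$\mathcal U$ with
$$
\nu_j=1+O(\ve),\qquad P_i=1+O(\ve),\qquad\im W=\sD+\calE+O(\ve)\,.
$$
If \eqref{eq.PS} failed, a sequence of such points would converge to a point of
$Z$. By Lemma~\ref{lem.Z}(a), the value of $\sD$ there would lie in
$[\sigma-2\delta,\sigma+2\delta]$. This contradiction proves \eqref{eq.PS}.

\smallskip
{\bf Step 4}: \emph{The flow.} Let $v$ be the vector field with components
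$\overline{\partial_kW}(|\partial_kW|^2+\ve_1)^{-1/2}$, where $\ve_1>0$ is so
small that $dW(v)\ge\|dW\|/2$ in the region \eqref{eq.PS}. Let
$\varphi:\BC\to[0,1]$ be smooth with bounded derivatives, equal to $1$ on
$\{|\im W-\sigma|\le\delta,\ \re W\ge-C_1\}$ and supported in
$\{|\im W-\sigma|\le2\delta,\ \re W\ge-C_1-1\}$. Move $\calC$ along
$-\varphi(W)\,v/dW(v)$ for time $C_0+C_1$.

This flow fixes $\partial\calC$, preserves $\im W$, and decreases $\re W$ at
the rate $\varphi(W)$. Each coordinate moves by at most $2(C_0+C_1)/\ve_0$. So
$\varrho'$ can be chosen before $y_1$ and $M$ so that $|\xi_j|<\varrho'$
throughout. On the part of $\calC$ that moves, the $\re\tau_{j,n}$ stay bounded
above. Hence the second derivatives of $W$ are bounded there, and the flow is
uniformly Lipschitz. Exponential decay and polynomial volume growth therefore
persist, and by Stokes' theorem \eqref{eq.expint} is unchanged.

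\smallskip
{\bf Step 5}: \emph{Conclusion.} At each point of the new chains, either
$\pm(\im W-\sigma)>\delta$, or $|\im W-\sigma|\le\delta$ and $\re W\le-C_1$.
Split $I=I_++I_-+I_0$ accordingly, and include in $I_0$ the part set aside in
Step~1. If $C_1$ is large, the three indicators satisfy
$$
H_0(y_0)<H(y_0),\qquad H_+(-y_1)\le C_0-y_1(\sigma+\delta),\qquad
H_-(y_1)\le C_0+y_1(\sigma-\delta)\,.
$$
Let $y_1$ be large. By convexity, if $H_+(y_0)\ge H(y_0)$ then the right
derivative of $H_+$ at $y_0$ is greater than $\sigma$. Likewise, if
$H_-(y_0)\ge H(y_0)$ then that of $H_-$ is smaller than $\sigma$. At least one
of these cases occurs. So immediately to the right of $y_0$, one of $H_\pm$
strictly exceeds the other two indicators. It then equals $H$ there, although
its right derivative at $y_0$ is not $\sigma$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm.2}(b)}\label{sec.upper}

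\subsection{An integral with idle parameters}

Let $\varpi$ be a square root of a root of unity of order $m$. After rescaling
$\lambda$, we put $p=\varpi e^{-1/(2m\lambda)}$, so that $Q=p^{2m}$. We have to
show that the indicator of $\hPhi_G$ is at most $2\Vol(G)|y|/m$.

Set $x_\gamma=\varpi^{\pm\beta_\gamma}e^{i\alpha_\gamma}$, with the lower sign
on $f_0$. The product of the $x_\gamma$ over a face or around a vertex is a
root of unity. So in suitable coordinates on $\BA$, each $x_\gamma$ is a
monomial times a root of unity. For an edge $e$ put $x_e=x_1x_{1'}$, and let
$x_{(1)},x_{(2)}$ be the variables at two corners of $f_0$. We apply
Lemma~\ref{lem.int} with
$$
\chi=\prod_{e\in E}\theta(s_e/x_e),\qquad
\chi_0=\prod_{i=1,2}\frac{\theta(a_i/x_{(i)})}
{(Qb_ix_{(i)}/a_i;Q)_\infty\,(-Qb_i;Q)_\infty}\,,
$$
where $s=(s_e)$ and $s'=(a_1,b_1,a_2,b_2)$ lie in unit tori. The mean of
$\chi_0$ is $1$, because $\sum_kQ^{k(k+1)/2}b^k/(Q;Q)_k=(-Qb;Q)_\infty$. Hence
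the integral
\begin{equation}\label{eq.Psi}
\Psi(s,\lambda)=\langle\chi\rangle
=\sum_{k\in\BZ^E}\psi(k)\prod_eQ^{k_e(k_e-1)/2}(\varpi_es_e)^{k_e}
\end{equation}
does not depend on $s'$. Here the $\varpi_e$ are constants of modulus one.

We have $1/g_p(u)=g_p(-p/u)$ and, by the triple product identity,
$$
g_p(u)=\prod_{j=0}^{2m-1}
\frac{\theta(p^ju)}{(Q;Q)_\infty(p^ju;Q)_\infty(-p^ju;Q)_\infty}\,.
$$
So $\Psi$ is an integral of the form \eqref{eq.I}, with parameters $(s,s')$,
times an eta quotient. The logarithm of the modulus of that quotient is
$C\re\lambda+o(|\lambda|)$, so it does not affect slopes. Each corner $\gamma$
contributes $4m$ indices to $\calD$. Their monomials $u_j$ are the $2m$-th
roots of $U_\gamma=x_\gamma^{2m}$, each taken twice.

Over a dense Zariski open set of parameters, only dominant strata of $Z$ occur,
and each is a submersion and a locally trivial fibration \cite[Cor.~5.1]{Ve}.
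Let $O\times O'$ be a product of small balls in the unit tori of $s$ and $s'$
that is contained in this set. Over it the strata have finitely many connected
components $Z_i$, each with connected fibers. By Lemma~\ref{lem.Z}(b), the
restriction of $\sD$ to $Z_i$ is a real analytic function $\sigma_i(s,s')$,
whose derivatives in the arguments of the parameters are the $\log|R_l|$.

\subsection{Critical values that do not move}

\begin{lemma}\label{lem.true}
If $\sigma_i$ does not depend on $s'$, then $|\sigma_i|\le2\Vol(G)/m$.
\end{lemma}

\begin{proof}
{\bf Step 1}: \emph{The face $f_0$.} Consider one factor of $\chi_0$, drop its
index, and put $\zeta=bx/a$. On $Z_i$ we have
$$
R_a=\frac{b(1-\zeta)}\zeta,\qquad R_b=\frac1{(1-\zeta)(1+b)}\,,
$$
and both have modulus one by hypothesis. So $|\zeta|=|1-\zeta|=1/|1+b|$, which
means that $\zeta=b/(1+b)$ or $\zeta=1/(1+b)$. The parameters form part of a
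holomorphic coordinate system on the stratum containing $Z_i$. Hence a rational
function on the stratum that vanishes on $Z_i$ is zero, and one of the two
equations holds on the whole stratum.

The first equation gives $R_a=R_b=1$. The second gives $R_a=b^2$ and $R_b=1/b$,
and contributes $2\,d\log a\wedge d\log b$ to the 2-form of
Lemma~\ref{lem.Z}(b). Restricting to constant $s$ shows that this is
impossible. Thus for both factors
$$
R_a=R_b=1,\qquad x=a/(1+b)\,.
$$
Now $\sum_ed\log s_e\wedge d\log R_e=0$, where $R_e=s_e/x_e$. By Cartan's
lemma, each $dR_e$ is a linear combination of the differentials of the
coordinates of $s$. So on $Z_i$ the $x_e$ are finite, nonzero, and depend only
on $s$. From now on we fix $s$.

\smallskip
{\bf Step 2}: \emph{The equations at an edge.} Take a point of $Z_i$ over
$(s,s')$, and a sequence in $\mathcal U$ converging to it. For a corner
$\gamma$ let $\ell_\gamma=U_\gamma^{-1}\prod_j(1-\zeta_j)$, where $j$ runs over
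its $4m$ indices. If $U_\gamma\to1$, then $\ell_\gamma\to0$. Otherwise
$\ell_\gamma\sim(1-U_\gamma)^2/U_\gamma$. The product of all the $\eta_j$
belonging to $\gamma$ is $1/\ell_\gamma$ times a root of unity. We use the
definition of $x_e$, and the equation $P=1$ in the direction $\mathsf s_e$, to
get
\begin{equation}\label{eq.edge}
U_1U_{1'}\to A_e,\qquad\qquad
\frac{\ell_2}{\ell_3}\cdot\frac{\ell_{2'}}{\ell_{3'}}\to B_e\,.
\end{equation}
By Step~1, the limits $A_e,B_e\in\BC^*$ do not depend on $s'$.

On each face $U_1U_2U_3=1$. Call the face \emph{nondegenerate} if none of the
three limits is $0$, $1$ or $\infty$. In that case the limits can be written
uniquely as $U_\gamma=z_\gamma/\tilde z_\gamma$ for two triples of shapes,
given by $\tilde z_1=(1-U_2)/(1-U_1U_2)$ and $z_1=U_1\tilde z_1$. Direct
substitution and the five-term relation give
\begin{equation}\label{eq.kummer}
\ell_2/\ell_3\to z_1\tilde z_1,\qquad\qquad
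\sum_{\gamma\in f}D(U_\gamma)=D(z_f)-D(\tilde z_f)\,.
\end{equation}

Suppose that $f$ is nondegenerate and its neighbor $f'$ is not. By
\eqref{eq.edge}, $U_{1'}\to A_e\tilde z_1/z_1$ and
$\ell_{2'}/\ell_{3'}\to B_e/(z_1\tilde z_1)$. Assume that the first limit is
not $1$. Then neither $U_{2'}$ nor $U_{3'}$ tends to $1$, since the second
limit is finite and nonzero. So one of them tends to $0$ and the other to
$\infty$, and $\ell_{2'}/\ell_{3'}\sim U_{1'}^{\pm1}$. In all cases one of the
relations
\begin{equation}\label{eq.bad}
z_1=A_e\tilde z_1,\qquad z_1^2=A_eB_e,\qquad\tilde z_1^2=B_e/A_e
\end{equation}
holds. If instead both faces are nondegenerate, then \eqref{eq.edge} becomes
\begin{equation}\label{eq.glue}
z_1z_{1'}=X_e,\quad\tilde z_1\tilde z_{1'}=\tilde X_e,\qquad\text{where}\quad
X_e^2=A_eB_e,\quad\tilde X_e^2=B_e/A_e\,.
\end{equation}

\smallskip
{\bf Step 3}: \emph{Propagation.} By Step~1, as $s'$ varies, the pair
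$(z_1,\tilde z_1)$ of $f_0$ covers an open subset of $\BC^2$. Along a spanning
tree of the dual graph, \eqref{eq.glue} expresses the shapes of each face as
M\"obius functions of those of $f_0$. There are finitely many possibilities for
these functions, independent of $s'$. So off finitely many curves in $\BC^2$,
the relations \eqref{eq.bad} never occur and all faces are nondegenerate.

One choice of the square roots $X,\tilde X$ occurs on a subset of $\BC^2$ of
positive measure. For this choice, both systems in \eqref{eq.glue} have
infinitely many solutions. By Lemma~\ref{lem.L}(b), $X$ and $\tilde X$ lie in
$L$. Each factor of $\chi_0$ contributes $D(b/(1+b))+D(-b)=0$ to $\sD$. By the
distribution relation, each corner contributes $D(U_\gamma)/m$. So
\eqref{eq.kummer} gives $\sigma_i=(\vol(X)-\vol(\tilde X))/m$.
\end{proof}

\subsection{End of the proof}

Let $\sigma$ be a slope of the indicator of $\Psi(s,\cdot)$, with $s\in O$. By
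Proposition~\ref{prop.slope}, for every $s'\in O'$ it is one of the numbers
$\sigma_i(s,s')$. By analyticity, some $\sigma_i(s,\cdot)$ is identically
$\sigma$. If $\sigma_i$ depends on $s'$, then $\sigma_i(s,\cdot)$ is constant
only for a null set of $s$. Countably many balls $O$ cover almost all of the
torus. So for almost every $s$, Lemma~\ref{lem.true} bounds all the slopes by
$2\Vol(G)/m$ in absolute value.

For real $\lambda$, the function $\Psi$ grows at most polynomially, by
\eqref{eq.Psi} and Lemma~\ref{lem.norm}(b). Hence for almost every $s$ its
indicator at $y$ is at most $\kappa=2\Vol(G)|y|/m$.

It remains to average over $s$. Fix $y$. By \eqref{eq.Psi} and
Lemma~\ref{lem.norm}(a), the functions
$$
\varphi_r(s)=\max\big\{r^{-1}\log|\Psi(s,r(1-iy))|-\kappa,\ 0\big\}
$$
are plurisubharmonic and uniformly bounded on $1\le|s_e|\le2$. They tend to $0$
almost everywhere on the unit torus. For a point with all $|s_e|=1+\ve$, the
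product of the harmonic measures of the annuli has bounded density on the unit
torus and mass $O(\ve)$ elsewhere. So $\varphi_r\le O(\ve)+o(1)$ uniformly on
the torus $|s_e|=1+\ve$. The mean of $\Psi$ over that torus is
$\psi(0)=\hPhi_G$. Letting $\ve\to0$ completes the proof.
\qed

\section{The growth of the stable coefficients}

\subsection{Proof of Theorem \ref{thm.2}(c)}

Put $V=\Vol(G)$, and let $H$ be the indicator of $\hPhi_G(e^{-1/\lambda})$. It
is even, because $\hPhi_G$ has real coefficients. Suppose that $H(y)<2Vy$ for
some $y>0$. Then $f(\lambda)=e^{-2iV\lambda}\hPhi_G(e^{-1/\lambda})$ decays
exponentially on the ray through $1-iy$. It is polynomially bounded on the real
axis, and hence between the two rays. Rotating the contour shows that for
every $k$ the integral
$$
\int_1^\infty\lambda^kf(\lambda)e^{-\ve\lambda}\,d\lambda
$$
stays bounded as $\ve\to0^+$. Now insert the expansion of part (a), to an order
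that makes the remainder integrable. The terms with $c\ne V$ oscillate and give
bounded contributions. The nonzero series with $c=V$ gives an unbounded one
when $k$ is large. This contradiction, together with part (b), proves
$H(y)=2V|y|$ for $y\ne0$. The case $y=0$ follows by continuity.
\qed

\subsection{Proof of Theorem \ref{thm.1}}

Let $f=(q)_\infty^a\hPhi_G$, where $a$ is $0$ or $c_1-2$, and put
$A'=a\pi^2/6$. Write $|q|=e^{-t}$. We claim that
\begin{equation}\label{eq.maxmod}
\limsup_{|q|\to1}\,t\log|f(q)|=\kappa:=\max_{y\in\BR}\frac{2V|y|-A'}{1+y^2}
=\frac{\sqrt{A'^2+4V^2}-A'}2\,.
\end{equation}
Note that $\kappa>0$ by Proposition~\ref{prop.max}(b). After passing to a
subsequence, a sequence with $|q|\to1$ falls into one of two cases.

{\bf Case 1}: $t/|1-q^l|\to0$ for every $l\ge1$. Since
$t|p|^l/|1-q^l|\le1/l$, dominated convergence gives
$t\sum_l|p|^l/(l|1-q^l|)\to0$. This sum also bounds $\log|(q)_\infty|$. So
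$t\log|f|\le o(1)$, by Lemma~\ref{lem.norm}(a) and
Proposition~\ref{prop.psi}.

{\bf Case 2}: $q=\zeta e^{-1/\lambda}$, where $\zeta$ is a fixed root of unity
of order $m$ and $\lambda=r(1-iy)$ with $y$ bounded. Then $rt=1/(1+y^2)$ and
$\log|(q)_\infty|=-r\pi^2/(6m^2)+o(r)$. Theorem~\ref{thm.2}(b) gives
$t\log|f|\le\kappa/m^2+o(1)$.

By Theorem~\ref{thm.2}(c), the value $\kappa$ is reached along a sequence with
$m=1$ and the optimal $y$. This proves \eqref{eq.maxmod}.

Cauchy's estimate with $t=\sqrt{\kappa/k}$ bounds the $k$-th coefficient of $f$
by $e^{(2+o(1))\sqrt{\kappa k}}$. Conversely, a bound $O(e^{2\sqrt{\kappa'k}})$
with $0<\kappa'<\kappa$ would give $t\log|f|\le\kappa'+o(1)$, contradicting
\eqref{eq.maxmod}. So the upper limit in the theorem is $2\sqrt\kappa$.
\qed

\subsection{Proof of Corollary \ref{cor.1}}

Let $T$ be the triangulation formed by the 3-cycle and its interior. By
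Proposition~\ref{prop.psi}(b), every zero of $\hPhi_T$ in the unit disc is a
zero of $\Phi_G$. Suppose that $\hPhi_T(e^{-1/\lambda})$ has no large zeros in
a sector around the positive axis. Then the functions
$r^{-1}\log|\hPhi_T(e^{-1/(r\lambda)})|$ are eventually harmonic on each
compact part of the sector.

Fix $\lambda_0$ in the sector with $\im\lambda_0>0$. By
Theorem~\ref{thm.2}(c) and Harnack's theorem, a sequence of these functions
converges to a harmonic function $u\le2\Vol(T)|\im\lambda|$, with equality at
$\lambda_0$. The maximum principle gives $u=2\Vol(T)\im\lambda$. But
$u(\bar\lambda)=u(\lambda)$ and $\Vol(T)>0$, a contradiction. This proves the
statement about zeros.

A nonzero weakly holomorphic modular form has no zeros in a small horodisc at a
cusp. For odd $b$, the series $h_b$ has no zeros, by the triple product
identity. For even $b$, it tends to $2/b$ as $q\to1$ nontangentially. So none
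of these functions has zeros accumulating in this way.
\qed

\appendix

\section{Computations}

Let $G$ be the bipyramid over an $n$-gon. Taking an apex for $o$ in
Proposition~\ref{prop.psi}, and placing the two apexes at $0$ and $\infty$, we
find
$$
\hPhi_G(q)=\sum_{b\in\BZ}q^bJ(b,0,0)^n,\qquad
\Vol(G)=\max\Big\{\sum_{i=1}^nD(z_i):\ z_1\cdots z_n=1\Big\}.
$$
When $6\mid n$ the volume is $nv_3$, and the maximizing polyhedron winds $n/6$
times around its axis. So polyhedra that are not embedded cannot be omitted
from the definition of $\Vol(G)$.

The table lists three small triangulations. Its last column is the second upper
limit of Theorem~\ref{thm.1}. After multiplication by $(q)_\infty^{c_1-2}$, the
three series agree with the entries $G^6_1$, $G^9_1$ and $Gv^6_{18}$ in the
tables of \cite{GNV}.
$$
\begin{array}{|l|l|c|c|}\hline
G&\hPhi_G(q)+O(q^4)&\Vol(G)&\text{rate}\\ \hline
\text{tetrahedron}&1-q-2q^2-2q^3&1.0149&1.073\\ \hline
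\text{triangular bipyramid}&1-2q-3q^2&2.0299&1.706\\ \hline
\text{octahedron}&1-3q-q^2+10q^3&3.6639&2.557\\ \hline
\end{array}
$$

\end{document}
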